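\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\bproof}{\noindent{\bf Proof: }}
\newcommand{\eproof}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}

\title{The Darcy-Forchheimer law as a limit of the Navier-Stokes equations\\ in a planar porous medium with or without a fracture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider steady viscous incompressible flow around finitely many circular grains in a periodic planar domain. For arbitrary positive Darcy and Forchheimer coefficients we construct a sequence of media, independent of the driving force, along which every solution of the Navier-Stokes equations with the no-slip condition converges to the solution of the Darcy-Forchheimer equation. There is no smallness assumption, and the quadratic term may dominate the linear one. We obtain in the same way a discrete fracture model coupling Darcy flow in the matrix with Darcy-Forchheimer flow in the fracture. The quadratic term comes from the kinetic energy lost by jets: we prove that every steady flow through a suitably shaped porous constriction obeys Torricelli's law up to an arbitrarily small error.
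\end{abstract}

\noindent{\bf Key-words:} flow in porous media, fractures, Darcy-Forchheimer flow, Navier-Stokes equations, homogenization, jets

\section*{Introduction}

Fast flow through a porous medium is commonly modeled by adding to Darcy's law the quadratic term proposed by Forchheimer \cite{Fo},
\[ (\alpha+\beta|u|)u+\nabla p=f . \]
The correction matters most in fractures, where velocities are largest. A model in which this law holds on a fracture, represented as an interface in a Darcy medium, was proposed in \cite{FRS}. Knabner and Roberts \cite{KR} proved that this model is well posed, as is the model with the nonlinear law in the matrix too. They also pointed to a difference in standing between the two laws: Darcy's law can be derived from the equations of viscous flow \cite{Ta,Al}, while the quadratic term is justified by experiment.

Much work has been aimed at removing this difference. Formal derivations use volume averaging \cite{Wh} or asymptotic expansions \cite{CLQ}, and it has been argued that jets in the pores are responsible for the quadratic term \cite{POPB}. The rigorous results concern weak inertia. Maru\v si\'c-Paloka and Mikeli\'c \cite{MM} obtained, for small data, a nonlinear filtration law defined by a cell problem. Its expansion in the velocity is polynomial \cite{BMM,BMW}, and under general assumptions the first correction to Darcy's law is cubic, not quadratic \cite{FGL}. At large macroscopic Reynolds number H\"ofer \cite{Ho} derived linear friction laws (see \cite{HH} for random media) and described the rigorous derivation of nonlinear laws such as Forchheimer's as apparently out of reach. Fracture models have been derived rigorously from Darcy flow in a thin layer; see \cite{HR} and the references there.

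In this paper we derive the Darcy-Forchheimer equation, and the fracture model of \cite{KR}, from the steady Navier-Stokes equations in the plane. The coefficients $\alpha$ and $\beta$ are prescribed arbitrarily. One sequence of media serves for all forces, so the nonlinearity is a property of the medium, and the ratio $\beta|u|/\alpha$ is unrestricted. The Reynolds number tends to infinity, so uniqueness is not available for the Navier-Stokes problem, and the convergence is proved for all of its solutions. The media are built for the purpose and have many scales. We do not claim that a natural medium obeys the law exactly, and we obtain no rate of convergence.

The construction has three levels. Clouds of very small grains produce a linear friction with any prescribed coefficient. This friction is used to shape constrictions with slightly permeable walls. Finally the constrictions are placed along lines in many directions. The main step is the analysis of one constriction, of unit width, crossed by a flux $q$ under a pressure drop $\Pi$. If its walls were impermeable, the pressure would be recovered behind the throat and almost nothing would be lost. With permeable walls there are no closed streamlines, and this forces the wall pressure to be at least the outlet pressure. From this we deduce that the momentum flux $\sigma$ through the throat is at most $q\sqrt{2\Pi}$. A monotonicity formula in the converging part gives $\sigma\ge\Pi+q^2/2$. The two inequalities are compatible only if $\Pi=q^2/2$.

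Several ingredients are borrowed. The first level is Allaire's theorem \cite{Al}, and the inviscid limit with friction uses the usual vorticity estimates for damped flows, as in \cite{BCT}. The lower bound on the pressure is Brillouin's condition, which is a postulate in the theory of free streamlines \cite{BZ} and is proved here. The loss itself is the one known in hydraulics under the names of Borda and Carnot. Maximum principles for the Bernoulli function are a standard tool for plane steady flows \cite{Am}, and our cut-off at the walls follows Kato \cite{Ka}. The limit flows in the constriction resemble the variational solutions of the Bernoulli problem studied in \cite{KW}. The weights of Section 4.1 are of the type introduced by Zhikov \cite{Zh}, and the idea of building a prescribed model by successive limits is that of \cite{CS}. The argument relies on the stream function; three dimensions and time-dependent flows remain open.

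The outline is as follows. Section 1 states the problems and the results. In Section 2 the grains are replaced by a friction term and the viscosity is removed. Section 3 treats a single constriction. The Darcy-Forchheimer equation is obtained in Section 4 for a simple domain and in Section 5 for a domain with a fracture. Two auxiliary results are proved in the Appendix.

\section{Formulation of the problems}

\subsection{Formulation with Navier-Stokes flow between the grains}

Let $\T=\R^2/\mathbb Z^2$. A \emph{medium} is a triple $(K,\rho,\mu)$, where $K\subset\T$ is a nonempty finite union of disjoint closed discs and $\rho,\mu>0$. For a Lipschitz vector field $f$ on $\T$ we consider
\[ (\mathcal P_{NS})\qquad \rho\,u\cdot\nabla u-\mu\Delta u+\nabla p=f,\quad \dv u=0\quad\text{in }\T\setminus K,\qquad u=0\quad\text{on }K. \]
A solution is a weak solution $u\in H^1(\T)^2$. By Leray's theorem there is at least one. A constant $f$ represents a mean pressure gradient $-f$, and then $(\mathcal P_{NS})$ is the usual cell problem of filtration theory.

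We write $u=\curl\psi=(\partial_2\psi,-\partial_1\psi)$ locally, and $\omega=\partial_1u_2-\partial_2u_1=-\Delta\psi$. Velocities are compared in the norm
\[ \|u\|_*=\sup\Big\{\int_\T u\cdot g\;:\;\|g\|_{W^{1,\infty}}\le1\Big\}, \]
which metrizes weak convergence on bounded sets of measures.

\subsection{Formulation with Darcy-Forchheimer flow in a simple domain}

Let $\alpha,\beta$ be measurable functions on $\T$, bounded above and below by positive constants. The problem
\[ (\mathcal P_{DF})\qquad (\alpha+\beta|u|)u+\nabla p=f,\qquad \dv u=0\qquad\text{in }\T \]
has a unique velocity $u_f$. It minimizes $\E_{\alpha,\beta}(u)-\int f\cdot u$ among divergence-free fields, where
\[ \E_{\alpha,\beta}(u)=\int_\T\frac\alpha2|u|^2+\frac\beta3|u|^3 . \]

\begin{theorem}\label{T1}
There are media $(K_n,\rho_n,\mu_n)$, depending only on $\alpha$ and $\beta$, with $\mu_n/\rho_n\to0$ and the following property. For every Lipschitz $f$ and every choice of solutions $u_n$ of $(\mathcal P_{NS})$ in these media,
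\[ \|u_n-u_f\|_*\longrightarrow0 . \]
The convergence is uniform with respect to the choice of solutions and to $f$ in bounded subsets of $W^{1,\infty}$.
\end{theorem}

\begin{remark}\rm
If $\alpha,\beta$ and $f$ are constant, the mean velocity $\bar u_n$ of any solution satisfies $(\alpha+\beta|\bar u_n|)\bar u_n\to f$, locally uniformly in $f\in\R^2$. In general the viscous dissipation $\mu_n\int|\nabla u_n|^2=\int f\cdot u_n$ tends to $\int\alpha|u_f|^2+\beta|u_f|^3$. The constants $\rho_n,\mu_n$ only fix units: $(\rho_n/\mu_n)u_n$ is a flow of unit density and viscosity under the force $(\rho_n/\mu_n^2)f$.
\end{remark}

\subsection{Formulation with Darcy-Forchheimer flow in a fracture}

Let $\gamma=\{x_2=0\}\subset\T$, and denote traces from above and below by $\pm$. Let $\alpha$ be as before, and let $\beta$ be either as before or identically zero. Let $\alpha_\gamma,\beta_\gamma,\kappa$ be measurable functions on $\gamma$, bounded above and below by positive constants. We consider
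\[ (\mathcal P_\gamma)\qquad
\begin{array}{lll}
(\alpha+\beta|u|)u+\nabla p=f, & \dv u=0 &\text{in }\T\setminus\gamma,\\[2pt]
(\alpha_\gamma+\beta_\gamma|u_\gamma|)u_\gamma+\partial_1p_\gamma=f_1, & \partial_1u_\gamma=u_2^--u_2^+ &\text{on }\gamma,\\[2pt]
p^-=p_\gamma+\kappa u_2^-, & p^+=p_\gamma-\kappa u_2^+ &\text{on }\gamma.
\end{array} \]
These are the two models of \cite{KR}, with scalar coefficients and coupling parameter $\xi=1$, in the periodic setting. The total flux is the divergence-free measure ${\bf u}=u\,dx+u_\gamma e_1\,dl|_\gamma$. In terms of its stream function, $u_\gamma=\psi^+-\psi^-$ and $u_2^\pm=-\partial_1\psi^\pm$. The weak solution ${\bf u}_f$ is the unique minimizer of $\E_\gamma({\bf u})-\int f\cdot{\bf u}$, where
\[ \E_\gamma({\bf u})=\E_{\alpha,\beta}(u)+\int_\gamma\frac{\alpha_\gamma}2u_\gamma^2+\frac{\beta_\gamma}3|u_\gamma|^3+\frac\kappa2\big((u_2^+)^2+(u_2^-)^2\big). \]

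\begin{theorem}\label{T2}
Theorem \ref{T1} holds with ${\bf u}_f$ in place of $u_f$, for media depending only on $\alpha,\beta,\alpha_\gamma,\beta_\gamma,\kappa$.
\end{theorem}

The media are obtained by successive limits, which we organize as follows. Fix $R$ and let $\mathcal F=\{f:\|f\|_{W^{1,\infty}}\le R\}$, a compact set for the uniform norm. We measure the distance between pairs $(f,u)$, $f\in\mathcal F$, by $\|f-f'\|_\infty+\|u-u'\|_*$. A set $\mathcal S$ of pairs is \emph{attainable} if for every $\iota>0$ there is a medium, with $\mu\le\iota\rho$, all of whose solution pairs lie within $\iota$ of $\mathcal S$. If the sets $\mathcal S_n$ are attainable, and every sequence $(f_n,u_n)\in\mathcal S_n$ has a subsequence converging to a point of $\mathcal S$, then $\mathcal S$ is attainable. The maps $f\mapsto u_f$ and $f\mapsto{\bf u}_f$ are continuous by strict convexity. It therefore suffices to show that their graphs are attainable for every $R$.

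\section{Euler-Brinkman as a limit of Navier-Stokes}

Let $\rho>0$ and let $M$ be a smooth positive function on $\T$. Consider
\begin{equation}\label{EB}
\rho\,u\cdot\nabla u+Mu+\nabla p=f,\qquad\dv u=0\qquad\text{in }\T .
\end{equation}
We call a solution \emph{regular} if $\omega\in L^\infty$ and, with $F=2R+|\nabla M||u|$,
\begin{equation}\label{reg}
\int M|u|^2=\int f\cdot u,\qquad\|\omega\|_\infty\le\|F/M\|_\infty,\qquad\int M\omega^2\le\int F^2/M .
\end{equation}

\begin{lemma}\label{LEB}
The set of pairs $(f,u)$ with $u$ a regular solution of (\ref{EB}) is attainable.
\end{lemma}
\bproof By Lemma \ref{LBr} of the Appendix, it suffices to add $-\mu\Delta u$ to the left side of (\ref{EB}) and let $\mu\to0$. The energy identity bounds $u$ in $L^2$. The vorticity satisfies
\[ \rho\,u\cdot\nabla\omega-\mu\Delta\omega+M\omega=\curl f+\nabla M\cdot\nabla\psi , \]
and the right side is at most $F$ in absolute value. The maximum principle and multiplication by $\omega$ give the two inequalities in (\ref{reg}). Since $\|u\|_\infty\le t\|\omega\|_\infty+C_t\|u\|_2$ for every $t>0$, the vorticity is bounded independently of $\mu$. A subsequence of the velocities converges uniformly, and the limit is a regular solution.
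\eproof

\section{The pressure drop across a single constriction}

\subsection{The constriction and its flows}

Put $a=1/4$. Fix a smooth nondecreasing function $\lambda$ with $\lambda=1$ on $[0,2]$ and $\lambda(t)=t$ for $t\ge3$. The constriction depends on five parameters
\[ k\ \text{large},\qquad\eta\ \text{small},\qquad H_0\ \text{large},\qquad\eps\ \text{small},\qquad\Lambda\ \text{large}, \]
each chosen after the preceding ones. Let $L=\eta H_0$. Choose a smooth even function $H(s)$ with $0\le H'\le kH$ for $s>0$ and
\[ H(s)=\cosh ks\quad\text{while }\cosh ks\le H_0/2,\qquad H(s)=H_0\lambda(|s|/L)\quad\text{for }|s|\ge L/2 . \]
We write $s=\eps x_1$ and $z=2|x_2|/H(\eps x_1)$. The \emph{channel} is $N=\{z<1\}$. It has width $1$ at the throat $s=0$, is straight for $L/2\le|s|\le L$, and consists of two narrow sectors near infinity. The friction coefficient is
\[ V=m^{1-\vartheta}W^\vartheta,\qquad m=\eps\lambda(\eps|x|/L)^{-a},\qquad W=\Lambda\lambda(\eps|x|/L)^{a}. \]
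Here $\vartheta$ is a fixed smooth nondecreasing function of $\Lambda^2(z-1)$, equal to $0$ for $z\le1$ and to $1$ in the \emph{walls} $\mathcal W_\pm=\{z>1+\Lambda^{-2},\ \pm x_2>0\}$. Note that $V=\eps$ in the part $|s|\le L$ of the channel.

A \emph{flow} is a solution in $\R^2$ of
\[ u\cdot\nabla u+Vu+\nabla p=0,\quad\dv u=0,\qquad\omega\in L^\infty,\quad\int V(|u|^2+\omega^2)<\infty . \]
Its dissipation is $D=\int V|u|^2$. The head $\Phi=p+|u|^2/2$ and the momentum flux $T=u\otimes u+pI$ satisfy
\begin{equation}\label{id}
\nabla\Phi=-Vu-\omega\nabla\psi,\qquad u\cdot\nabla\omega+V\omega=\nabla V\cdot\nabla\psi,\qquad\dv T=-Vu .
\end{equation}

The walls are Lipschitz epigraphs, uniformly in $\Lambda$. By Hardy's inequality there are constants $\psi_\pm$ with
\begin{equation}\label{Hardy}
\int_{\mathcal W_\pm}(1+|x|)^{a-2}|\psi-\psi_\pm|^2\le C\int_{\mathcal W_\pm}(1+|x|)^a|u|^2\le CD/\Lambda ,
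\end{equation}
where $C$ does not depend on $\Lambda$. In $N$ the function $|\nabla\Phi|/|x|$ is integrable at infinity, by (\ref{id}) and the Cauchy-Schwarz inequality. Hence the means of $\Phi$ over the right and left arcs of $N\cap\{|x|=r\}$ have limits $P_+$ and $P_-$. Moreover the mean of $|p-P_\pm|$ over the corresponding half of $N\cap\{r<|x|<2r\}$ tends to zero. The \emph{flux} and the \emph{pressure drop} are
\[ q=\psi_+-\psi_-,\qquad\Pi=P_--P_+ . \]

\begin{proposition}\label{P1}
For all $Q,\iota>0$ the parameters can be chosen so that every flow with $|q|\le Q$ and $D\le Q$ satisfies
\[ \big|\Pi-\tfrac12|q|q\big|\le\iota . \]
\end{proposition}

The proof occupies the rest of this section. If $u\equiv0$ then $q=\Pi=0$, so we assume $u\not\equiv0$. We normalize $\psi_-=0$ and $P_+=0$.

\begin{lemma}\label{Lstream}
After a reflection in $x_1$ if necessary, $q>0$, $\Pi>0$, $0\le\psi\le q$ and $0\le\Phi\le\Pi$. For almost every $c\in(0,q)$ the set $\{\psi=c\}$ is a single curve. It runs from infinity in $\{x_1<0\}$ to infinity in $\{x_1>0\}$, and $\Phi$ decreases along it from $\Pi$ to $0$. For bounded Borel functions $b$ and $\chi$,
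\begin{equation}\label{coarea}
\int b(\Phi)\chi(\psi)V|u|^2=\int_0^\Pi b\ \int_0^q\chi ;\qquad\text{in particular }D=q\Pi .
\end{equation}
\end{lemma}
\bproof The head is locally Lipschitz, and $\psi\in W^{2,r}_{loc}$ for all $r<\infty$. So almost every value of $\psi$ is regular \cite{DP}. Along a regular level curve, oriented by $u$, we have $d\Phi/dl=-V|u|<0$. No such curve is closed. Therefore $\psi$ satisfies the weak maximum and minimum principles, and the Courant-Lebesgue lemma gives, for concentric discs,
\begin{equation}\label{CL}
(\osc_{B_r}\psi)^2\le\frac C{\log(r'/r)}\int_{B_{r'}}|u|^2 .
\end{equation}
Apply (\ref{Hardy}) and (\ref{CL}) in the discs $B_{|x|/2}(x)$ centered on the $x_2$-axis. This shows that $\psi\to\psi_\pm$ along that axis.

Choose $r_i\to\infty$ with $r_i\int_{|x|=r_i}V(|u|^2+\omega^2)\,dl\to0$. Each of these circles consists of two arcs where $V\ge1$, which meet the $x_2$-axis, and two arcs where $V\le1$, which contain the arcs of $N$. On the former the oscillation of $\psi$ tends to zero. On the latter the oscillation of $\Phi$ tends to zero, by (\ref{id}) and $V\ge cr_i^{-a}$.

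Let $c\ne\psi_\pm$ be a regular value. Each end of a component of $\{\psi=c\}$ goes to infinity and eventually stays in one half-plane $\pm x_1>0$. It crosses the circles on arcs of the second kind, so $\Phi\to P_\pm$ along it. Since $\Phi$ is strictly monotone, $P_-\ne P_+$, and we may assume $P_->P_+$. Then every component runs from left to right and separates the two ends of the $x_2$-axis, with $\psi>c$ on its upper side. The components meet the axis in a compact set, so they are finite in number. There cannot be two, since $\psi-c$ would change sign between consecutive ones without vanishing. Thus a nonempty $\{\psi=c\}$ is a single curve, and $\psi_-<c<\psi_+$.

These curves are dense in $\{u\ne0\}$, and $\Phi$ is locally constant in the interior of $\{u=0\}$. This gives the bounds on $\Phi$. The coarea formula gives (\ref{coarea}).
\eproof

\subsection{The limit of impermeable walls}

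Let $S_\eps(s)$ and $E_\eps(s)$ be the integrals of $T_{11}$ and $|u|^2$ over the cross-section of $N$ at $x_1=s/\eps$.

\begin{lemma}\label{Lwall}
Fix $k,\eta,H_0,\eps$. The following hold as $\Lambda\to\infty$, uniformly for flows with $q\le Q$ and $D\le Q$.
\begin{itemize}
\item[(i)] There are numbers $\delta_\Lambda\to0$ such that $|\psi-\psi_\pm|\le\delta_\Lambda$ at all points with $z\ge1$, $\pm x_2>0$, and either $|x|\le\log\Lambda$ or $x_1=0$.
\item[(ii)] There is a function $\varpi$ on $\partial N$ with $0\le\varpi\le\Pi$ such that, for Lipschitz fields $X$ supported in a fixed disc,
\[ \int_N(T:\nabla X-m\,u\cdot X)=\int_{\partial N}\varpi\,X\cdot n+o(1)\|X\|_{W^{1,\infty}} . \]
\item[(iii)] $\Pi\le C(kD+\sqrt D)+o(1)$. If $g\ge0$ is smooth, has integral one and is supported in $\pm(L/2,L)$, then $|\int gS_\eps/H_0\,ds-P_\pm|\le C\sqrt\eta+o(1)$. Here $C$ depends only on $Q$.
\item[(iv)] $|\omega|\le C\eps$ almost everywhere in $\{\delta_\Lambda<\psi<q-\delta_\Lambda,\ |x|\le2L/\eps\}$, with $C$ depending only on $Q$ and $k$.
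\end{itemize}
\end{lemma}
\bproof (i) Let $z(x)\ge1$, $|x|\le\log\Lambda$ and $r=\Lambda^{-1/4}$. We have $\int_{B_1(x)}|u|^2\le C(\log\Lambda)^a$, so (\ref{CL}) gives $(\osc_{B_r(x)}\psi)^2\le C(\log\Lambda)^{a-1}$. The disc $B_r(x)$ contains a disc of radius $cr$ lying in the wall. By (\ref{Hardy}), that disc contains a point where $|\psi-\psi_\pm|\le C\Lambda^{-1/4}\log\Lambda$. On the rest of the axis, the argument of Lemma \ref{Lstream} gives the bound $C\Lambda^{-1/2}$.

(ii) By (i) and (\ref{coarea}), the dissipation $d$ in $\{z\ge1,\ |x|\le\log\Lambda\}$ is at most $2\delta_\Lambda\Pi$. Let $\chi(z)$ equal $1$ for $z\le1+\Lambda^{-2}$ and decrease linearly to $0$ over an interval of length $1/\Lambda$. Test $\dv T=-Vu$ with $\chi X$. The part of its support outside $N$ has area $O(1/\Lambda)$, and there $c\le V\le C\Lambda$. On this part
\[ \int|T|\le C(d+\Pi/\Lambda),\qquad\int V|u|\le C\sqrt d,\qquad\int|u|^2|\nabla\chi|\le Cd, \]
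the last because $V\ge\Lambda$ where $\nabla\chi\ne0$. There remains the term $\int\Phi\,X\cdot\nabla\chi$. It equals $-\int_{\partial N}\varpi X\cdot n+O(\Pi/\Lambda)\|X\|_{W^{1,\infty}}$, where $\varpi$ is the mean of $\Phi$ on the vertical segments across the support of $\nabla\chi$. Lemma \ref{Lstream} gives $0\le\varpi\le\Pi$. This proves (ii) with $o(1)(1+\Pi)$ in place of $o(1)$. The extra factor is removed by (iii).

(iii) Let $\Psi$ be smooth, odd and equal to $1/2$ on $[1/4,\infty)$. For large $\varrho$ let $\varphi$ be the curl of a function equal to $x_2/H$ for $|x_1|\le\varrho$ and to $\Psi(x_2/H)$ for $|x_1|\ge2\varrho$, interpolated by a cut-off in $x_1/\varrho$. Then $\varphi$ is divergence free, is tangent to $\partial N$ and has unit flux. For $|x_1|\ge2\varrho$ it vanishes near $\partial N$. Let $G(s)$ be smooth and constant near $\pm\infty$. We test with $G\varphi$, using (ii) in a bounded region and the equation itself outside it, and obtain
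\[ \int_N\eps G'(T\varphi)_1+\int_NG\,(u\otimes u:\nabla\varphi-m\,u\cdot\varphi)=G(\infty)P_+-G(-\infty)P_-+o(1)(1+\Pi). \]
For $0\le G\le1$ the second integral is at most $D\sup|\nabla\varphi|/m+(D\int m|\varphi|^2)^{1/2}$, the supremum and integral being taken where $G\neq0$. The region $|x_1|\ge\varrho$ contributes $O(\varrho^{a-2})$ to the supremum and $O(\varrho^{-a})$ to the integral, which is negligible for large $\varrho$. Elsewhere $\varphi=(1/H,\ \eps x_2H'/H^2)$, so $|\nabla\varphi|/m\le Ck$ and $\int m|\varphi|^2\le C$. On $|s|\ge L/2$ these bounds improve to $C/(LH_0)+O(\eps)$ and $C\eta$. Taking $G=1$ gives the first assertion. Taking $G'=\pm g$, with $G$ vanishing at the opposite end, gives the second.

(iv) Parametrize a streamline by time. Then $\int V|u|^2dt\le\Pi$, and on almost every streamline $\dot\omega+V\omega=\nabla V\cdot\nabla\psi$. Duhamel's formula and the Cauchy-Schwarz inequality give, for $t_0<t$,
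\[ |\omega(t)|\le|\omega(t_0)|\exp\Big(-\int_{t_0}^tV\Big)+\sqrt\Pi\,\sup_{[t_0,t]}|\nabla\log V|,\qquad\int_{t_0}^tV\,dt\ge\frac1\Pi\Big(\int V\,dl\Big)^2 . \]
Letting $t_0\to-\infty$ shows that $|\omega|\le C\Lambda^3$. For a point of the set in (iv), let $t_0$ be the last earlier time at which $|x|=\log\Lambda$. By (i) the streamline stays in $N$ after $t_0$, and there $|\nabla\log V|\le C\eps$. Also $\int V\,dl\ge c(\log\Lambda)^{1-a}$. The first term is thus at most $C\Lambda^3\exp(-c(\log\Lambda)^{3/2})$, which tends to zero.
\eproof

We record a consequence of (i). A streamline with $\delta_\Lambda<\psi<q-\delta_\Lambda$ cannot go around a wall. So it crosses every cross-section of $N$ with $|s|\le L$, and it can pass from one side of such a section to the other only through the section itself.

\subsection{The slender limit}

We now fix $k,\eta,H_0$ and let $\eps\to0$. We take $\Lambda=\Lambda(\eps)$ so large that $\delta_\Lambda$ and the errors $o(1)$ in Lemma \ref{Lwall} are at most $\eps^2$, the disc in (ii) being $\{|x|\le2L/\eps\}$. Consider a sequence of flows, indexed by $\eps$, whose fluxes and pressure drops converge to $q>0$ and $\Pi$. We pass to subsequences without comment.

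\begin{lemma}\label{L1d}
On $(-L,L)$, $S_\eps$ converges weakly to a Lipschitz function $S$. Put $\sigma=S/H$. There is a function $P\ge0$ such that the cross-sectional mean of $\Phi_\eps$ converges weakly to $\Theta=(\sigma+P)/2$, and
\begin{equation}\label{ode}
S'=PH'-q,\qquad\int_{-L}^L(S-PH)_+\,ds\le q\Pi,\qquad|\sigma(-L)-\Pi|+|\sigma(L)|\le C\sqrt\eta .
\end{equation}
\end{lemma}
\bproof By (\ref{coarea}), $\int_{-L}^LE_\eps\,ds\le q\Pi+o(1)$, so $S_\eps$ is bounded in $L^1$. Let $P$ be the weak-$*$ limit of the mean of $\varpi$ over the two sides of the channel. In Lemma \ref{Lwall}(ii), the fields $X=(g(\eps x_1),0)$ give $S'=PH'-q$. The fields $X=(0,\eps g(\eps x_1)x_2)$ give $\int T_{22}\,dx_2\rightharpoonup PH$. Now use $T_{11}+T_{22}=2\Phi$ and $T_{11}-T_{22}\le|u|^2$. The last inequality follows from Lemma \ref{Lwall}(iii), since $\sigma$ varies by at most $q\eta$ on each straight part.
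\eproof

We also need the flow on the scale of the width. Call a sequence of abscissae $x^\eps$, with $\eps x^\eps\to s\in(-L,L)$, \emph{good} if $\int_{N\cap\{|x_1-x^\eps|<\varrho\}}|u_\eps|^2$ is bounded for every $\varrho$. By the Hardy-Littlewood maximal inequality, good sequences can be selected from any sets of abscissae of measure at least $c/\eps$ in a compact part of this range.

\begin{lemma}\label{Lstrip}
Translate the flows by a good sequence. Then $\psi_\eps\to\psi$ locally uniformly, $u_\eps\to u$ in $L^2_{loc}$ and $\Phi_\eps\rightharpoonup\Phi$ weakly-$*$ in the strip $|x_2|<H(s)/2$. The function $\psi$ equals $0$ below the strip and $q$ above it, and satisfies (\ref{CL}). Put $\mathcal C=\{0<\psi<q\}$.
\begin{itemize}
\item[(a)] In $\mathcal C$, $\psi$ is harmonic, $\Phi_\eps\to\Phi$ locally uniformly, and $\Phi$ is locally constant. The function $\psi$ maps each component of $\mathcal C$ onto $(0,q)$.
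\item[(b)] $\int T:\nabla X=0$ for smooth compactly supported $X$ tangent to the sides of the strip, and $\int T_{11}\,dx_2=S(s)$.
\item[(c)] $\Phi\le\sup_{\mathcal C}\Phi$ almost everywhere in the strip.
\item[(d)] Let $U=q/H(s)$ and suppose that $e=q^{-2}\int_{|x_1|<2H(s)}|u-Ue_1|^2\le\bar e$, the integral being over the strip. At every point with $x_1=0$ and $\delta q\le\psi\le(1-\delta)q$,
\[ |\Phi-\sigma(s)+U^2/2|\le C(\bar e,\delta)\sqrt e\;U^2 . \]
\end{itemize}
\end{lemma}
\bproof By (\ref{coarea}), the integral of $|u_\eps|^2$ over the part of $\{|x|\le2L/\eps\}$ where $\psi_\eps$ is within $\delta_\Lambda$ of its extreme values is $O(\delta_\Lambda/\eps)$. This part contains the exterior of $N$. So (\ref{CL}) gives locally uniform convergence of $\psi_\eps$. In the remaining part $|\Delta\psi_\eps|\le C\eps$. Hence $\psi$ is harmonic in $\mathcal C$, and $u_\eps\to u$ and $\nabla\Phi_\eps\to0$ locally uniformly there.

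Let $\zeta\ge0$ be a cut-off supported in $\{\psi<q\}$. Multiplying $\Delta\psi_\eps$ by $\zeta\,(\min(\psi_\eps,t)-\delta_\Lambda)_+$ gives $\int_{\{\psi_\eps<t\}}\zeta|u_\eps|^2\le Ct+o(1)$. The same holds near the value $q$. Strong convergence in $L^2_{loc}$ follows.

Suppose that $\psi$ stayed away from $q$ on a component of $\mathcal C$. Its restriction to that component, extended by zero, would be a bounded nonconstant subharmonic function in the plane, which is impossible. The value $0$ is symmetric. This proves (a).

The first assertion of (b) is the limit of Lemma \ref{Lwall}(ii). For the second, take $X=(G,0)$ with $G'=g_1(x_1-x^\eps)-\eps g_2(\eps x_1)$, where $g_1,g_2$ are bump functions of integral one, and compare with $S'=PH'-q$. Assertion (c) is Lemma \ref{Ldead} of the Appendix.

For (d), rescale so that $H=q=U=1$. By (\ref{CL}), a disc of radius $r(\bar e,\delta)$ about the given point lies in $\mathcal C$. Let $b$ be a bump function of integral one in this disc, and let $\bar b=\int b\,dx_2$. The field $X=(0,\int_{-1/2}^{x_2}(b-\bar b))$ is admissible in (b), and $\dv X=b-\bar b$. Write $T=\Phi I+Z$ with $Z=u\otimes u-|u|^2I/2$. Then $\int\Phi(b-\bar b)=-\int Z:\nabla X$ and $\sigma=\int\bar b\,(\Phi+Z_{11})$. At the given point, therefore,
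\[ \Phi-\sigma=-\int Z:\nabla X-\int\bar b\,Z_{11}. \]
The right side equals $-1/2$ when $u=e_1$. In general it differs from $-1/2$ by at most $C(r)(\sqrt e+e)$.
\eproof

\subsection{The two bounds on the momentum flux at the throat}

In the next two lemmas $C$ without arguments depends only on $Q$.

\begin{lemma}\label{Lup}
We have $\sigma(0)\ge\Pi+q^2/2-C(k^{-1}+\sqrt\eta)-o(1)$. Here $o(1)\to0$ as $H_0\to\infty$ with $k,\eta$ fixed, uniformly for $q$ bounded away from zero.
\end{lemma}
\bproof \emph{Step 1: a section where the flow is nearly uniform.} Let $U=q/H_0$. On the straight part $(-L,-L/2)$ we have $\sigma'=-U$, and
\[ e_\eps(s):=\int|u_\eps-Ue_1|^2dx_2=E_\eps(s)-qU+o(1)\quad\text{as }\eps\to0. \]
Take three intervals $I_1<I_0<I_2$ of length $L/20$ in this part, separated from each other and from its ends. Since $\int e_\eps\,ds\le Q+o(1)$, the maximal inequality gives good sequences with limits $s_1\in I_1$ and $s_2\in I_2$ for which
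\[ e\le\bar e:=C/(\eta q^2). \]
By Lemma \ref{Lstrip}(a) and (d), a streamline with $\delta q\le\psi_\eps\le(1-\delta)q$ has head $\sigma(s_i)$, up to an error $C(\bar e,\delta)U^2$, each time it crosses the section $x^\eps_i$. Its part between the two sections comes after its first crossing of the first section and before its last crossing of the second. So the head it loses there is at most $U(s_2-s_1)+C(\bar e,\delta)U^2$. The other streamlines dissipate at most $2\delta Q$ in the limit. It follows that
\[ \limsup_{\eps\to0}\int_{s_1}^{s_2}e_\eps\,ds\le C(\bar e,\delta)U^2+2\delta Q . \]
The maximal inequality now gives a good sequence $x_0^\eps$, with limit $s_0\in I_0$, for which $e\le C(C(\bar e,\delta)U^2+\delta)/(\eta q^2)$. This is as small as we wish if we take $\delta$ small and then $H_0$ large.

Choose a regular streamline with $\psi_\eps\to q/2$ and call it central. Let $B_0$ be the limit of its head at its first crossing of the section $x_0^\eps$. Lemma \ref{Lstrip}(d) gives
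\begin{equation}\label{inlet}
\sigma(s_0)-B_0=(\tfrac12+o(1))U^2\qquad\text{as }H_0\to\infty .
\end{equation}

\emph{Step 2: a bound for the head.} Put $B(s)=B_0-q\int_{s_0}^sds'/H$. We claim that $\Theta\le B$ almost everywhere on $(s_0,0)$.

Take a good sequence with limit $s\in(s_0,0)$. Consider a component of $\mathcal C$ for its limit flow, and let $B_1$ be the value of $\Phi$ on it. For small $\delta>0$ choose a compact arc $\Sigma_1$ in this component on which $\psi$ takes all values in $[\delta/2,q-\delta/2]$. Choose a similar arc $\Sigma_0$ for the limit flow at $s_0$, in the component containing the first crossing of the central streamline. We regard these arcs as placed near the corresponding abscissae. On them $\Phi_\eps$ tends uniformly to $B_1$ and $B_0$.

The central streamline meets $\Sigma_1$ after its first crossing of $x_0^\eps$, so $B_1\le B_0$. For small $\eps$, every regular streamline with $\delta<\psi_\eps<q-\delta$ contains an arc joining $\Sigma_0$ to $\Sigma_1$. This arc lies in $\mathcal G=\{B_1-\delta<\Phi_\eps<B_0+\delta\}$ and crosses all intermediate sections. On each such section $\int_{\mathcal G}|u_1|\,dx_2\ge q-2\delta$, and so $\int_{\mathcal G}|u|^2dx_2\ge(q-2\delta)^2/H$. By (\ref{coarea}),
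\[ q(B_0-B_1+2\delta)\ge(q-2\delta)^2\int_{s_0}^s\frac{ds'}H . \]
Hence $B_1\le B(s)$. By Lemma \ref{Lstrip}(c), $\Phi\le B(s)$ in the whole strip.

Suppose the claim were false. Then on some interval $I$, compactly contained in $(s_0,0)$, the mean of $\Theta$ would exceed $\sup_IB+2\iota$, with $\iota>0$. Since $\Phi_\eps$ is bounded, its mean over $N\cap\{|x_1-x^\eps|<1\}$ would exceed $\sup_IB+\iota$ for a set of abscissae $x^\eps\in I/\eps$ of measure at least $c/\eps$. A good sequence chosen from these sets contradicts the preceding paragraph.

\emph{Step 3: monotonicity.} Let $Y=\sigma-B$. On $(s_0,0)$ we have $H'\le0$, so (\ref{ode}) and Step 2 give
\[ Y'=(P-\sigma)\frac{H'}H=2(\Theta-\sigma)\frac{H'}H\ge-2Y\frac{H'}H . \]
Thus $H^2Y$ is nondecreasing, and (\ref{inlet}) gives $Y(0)\ge q^2/2-o(1)$. Finally $\int_{-L}^0ds/H\le2/k+2\eta$. With (\ref{ode}) and (\ref{inlet}) this gives $B(0)\ge\Pi-C(k^{-1}+\sqrt\eta)-o(1)$.
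\eproof

\begin{lemma}\label{Ldown}
If $\tau>0$ and $\cosh k\tau\le H_0/2$, then
\[ \tau\sigma(0)\le q\Pi+\tfrac12q\tau^2+C\tau\big(k^{-1}+\sqrt\eta\,e^{k\tau}\big). \]
\end{lemma}
\bproof Since $P\ge0$ and $H'\ge0$ for $s>0$, we have $S(s)\ge\sigma(0)-qs$. On the other hand, put $J=S-PH$. Then $\sigma'=-JH'/H^2-q/H$. For $0\le s\le\tau$ we have $\int_s^Lds'/H\le2/(kH(s))+2\eta$, and so by (\ref{ode})
\[ S(s)\le H(s)\int_s^LJ_+\frac{H'}{H^2}\,ds'+C\big(k^{-1}+\sqrt\eta\,e^{k\tau}\big). \]
Integrate over $(0,\tau)$. The weight multiplying $J_+(s')$ is
\[ \frac{H'(s')}{H(s')^2}\int_0^{\min(s',\tau)}\cosh ks\,ds\le\frac{\sinh(k\min(s',\tau))}{H(s')}\le1 , \]
and $\int J_+\le q\Pi$. Comparing the two bounds for $\int_0^\tau S$ gives the result.
\eproof

\noindent{\bf Proof of Proposition \ref{P1}:} Consider the limit points of the pairs $(q,\Pi)$ as $\eps\to0$ with $\Lambda=\Lambda(\eps)$, then $H_0\to\infty$, then $\eta\to0$. By Lemma \ref{Lwall}(iii), $\Pi$ stays bounded in these limits, and $\Pi=0$ if $q=0$. If $q>0$, Lemmas \ref{Lup} and \ref{Ldown} apply. In both cases
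\[ \tau\big(\Pi+\tfrac12q^2\big)\le q\Pi+\tfrac12q\tau^2+C\tau/k\qquad\text{for all }\tau>0 . \]
Since $q\Pi\le Q$, the choice $\tau=1$ bounds $\Pi$ independently of $k$. Let $k\to\infty$. A limit point with $q=0$ has $\Pi=0$. For a limit point with $q>0$, take $\tau=(\Pi+q^2/2)/q$. This gives $(\Pi+q^2/2)^2\le2q^2\Pi$, that is,
\[ \big(\Pi-\tfrac12q^2\big)^2\le0 . \]
All iterated limit points therefore lie on the curve $\Pi=q^2/2$, and the parameters can be chosen one after another as required.
\eproof

\section{Darcy-Forchheimer as a limit of Navier-Stokes - Simple Domain}

\subsection{Finitely many constrictions in a Darcy medium}

Let $x_j$ be finitely many points of $\T$, each with a direction and a number $b_j>0$. Near $x_j$ we use polar coordinates $(r,\theta)$, with $\theta=0$ in the given direction. Let $A$ be smooth and positive away from the points. Near $x_j$ we assume
\[ A=c_j(x)\,r^{a\cos2\theta},\qquad\text{with }\log c_j\text{ and }r\nabla\log c_j\text{ bounded.} \]
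Let $\mathcal X$ be the Hilbert space of divergence-free fields on $\T$ with $\int A|u|^2<\infty$.

In the two sectors $|\theta\mp\pi/2|<\pi/8$ we have $A\ge cr^{-a/2}$. So the stream function of $u\in\mathcal X$ has a limit $\psi_j^\pm$ at $x_j$ along almost every ray of each sector. The flux $q_j(u)=\psi_j^+-\psi_j^-$ is a continuous linear form on $\mathcal X$. If $q_j(u)=0$, then $A|\psi-\psi_j^+|^2/r^2$ is integrable near $x_j$. This follows from Hardy's inequality on the rays of the two sectors and Poincar\'e's inequality on circles, along which $r^{a\cos2\theta}$ decreases away from the sectors. Cutting off $\psi-\psi_j^+$ and mollifying, we see that smooth divergence-free fields vanishing near the points are dense in $\bigcap_j\ker q_j$. Put
\[ \E_A(u)=\frac12\int A|u|^2+\sum_j\frac{b_j}3|q_j(u)|^3 . \]

\begin{proposition}\label{P2}
The set of pairs $(f,u)$ with $u$ the minimizer of $\E_A(u)-\int f\cdot u$ on $\mathcal X$ is attainable.
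\end{proposition}
\bproof Let $V$ be given by Proposition \ref{P1}, for a small $\iota$ and a number $Q$ fixed below. For small $h>0$ let $\rho=h^2$ and $h_j=h/\sqrt{2b_j}$. Near $x_j$ let $y=(x-x_j)/h_j$, in the rotated frame. Define
\[ M_h=(2b_jV(y))^{1-\chi}A^\chi\quad\text{for }r\le2\sqrt h,\qquad M_h=A\quad\text{elsewhere}. \]
Here $\chi$ is a smooth function of $r/\sqrt h$, equal to $0$ for $r\le\sqrt h$ and to $1$ for $r\ge2\sqrt h$. With $\ell=1+\operatorname{dist}(x,\{x_j\})/h$ we have
\begin{equation}\label{Mh}
M_h\ge c\,\ell^{-a},\qquad h|\nabla\log M_h|\le C\ell^{-1/2},\qquad\int M_h^{-1}\to\int A^{-1},\qquad\int M_h^{-3}\le C .
\end{equation}
Let $u_h$ be regular solutions of (\ref{EB}) with forces $f_h\to f$. By Lemma \ref{LEB} it suffices to study their limit points.

By (\ref{reg}), $\int M_h|u_h|^2\le R^2\int M_h^{-1}$. So $u_h\rightharpoonup u$ in $L^{3/2}$, with $u\in\mathcal X$ and $\int A|u|^2\le R^2\int A^{-1}$. These bounds do not involve $V$ in the limit. We fix $Q$ larger than all the numbers $R^2\int A^{-1}/(2b_j)$ and than the resulting bounds for $|q_j(u)|$. Away from the points the inertial term tends to zero in distributions. By density,
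\begin{equation}\label{outer}
\int Au\cdot v=\int f\cdot v\qquad\text{for all }v\in\textstyle\bigcap_j\ker q_j .
\end{equation}

\emph{The flow near $x_j$.} The interior estimate for the div-curl system in discs of radius $th$, $t\le1$, gives $h|u_h|\le C(\ell^{a/2}/t+t\|h^2\omega_h\|_\infty)$. Insert this and (\ref{Mh}) in (\ref{reg}), and take $t$ small. We find that $\|h^2\omega_h\|_\infty$ and $h^2\int M_h\omega_h^2$ are bounded. For $r\le\sqrt h$, the functions $h_ju_h$ and $p_h/(2b_j)$ of the variable $y$ satisfy the equations of Section 3.1 with the force $h_jf_h/(2b_j)$. Up to constants in the pressure, they converge locally uniformly to a flow with $D\le Q$. Let $\hat q_j$ and $\Pi_j$ be its flux and pressure drop.

\emph{Matching the fluxes.} In the sectors $|\theta\mp\pi/2|<\pi/8$ we have $M_h\ge c\min(|y|,1/r)^{a/2}$ for large $|y|$. So the angular mean of $\psi_h$ over such a sector changes by at most $C(\varrho^{-a/4}+r_0^{a/4})$ between $|y|=\varrho$ and $r=r_0$. Letting $h\to0$, then $\varrho\to\infty$ and $r_0\to0$, gives $\hat q_j=q_j(u)$.

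\emph{Matching the pressures.} Let $\varphi_j$ be the curl of a function of $\theta$ times a radial cut-off equal to one near $x_j$. We take the function of $\theta$ to be $\pm1/2$ in the upper and lower walls, and to vary only inside the two sectors of the channel. Then $\varphi_j\in\mathcal X$ and $q_i(\varphi_j)=\delta_{ij}$. Test (\ref{EB}) with $\varphi_j$ multiplied by a radial cut-off that rises from $0$ to $1$ on $\varrho<|y|<2\varrho$.

By (\ref{Mh}) the inertial term is $O(\varrho^{a-2})$. In the sectors of the channel $M_h\le C\min(|y|,1/r)^{-a/2}$, so the region $r<r_0$ contributes $O(\varrho^{-a/4}+r_0^{a/4})$ to the friction term. The pressure term is the difference of two weighted means of $p_h$ over the annulus, and it tends to $2b_j\Pi_j$. In the same iterated limit we obtain
\[ \int Au\cdot\varphi_j+2b_j\Pi_j=\int f\cdot\varphi_j . \]
Together with (\ref{outer}) and Proposition \ref{P1}, this gives
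\[ \int Au\cdot v+\sum_j2b_j\Pi_j\,q_j(v)=\int f\cdot v\quad\forall v\in\mathcal X,\qquad\big|2\Pi_j-|q_j(u)|q_j(u)\big|\le2\iota . \]
Subtract the Euler-Lagrange equation of the minimizer $u^*$ and take $v=u-u^*$. By monotonicity $\|u-u^*\|_{\mathcal X}\le C\iota$, with $C$ depending only on $A$ and the $b_j$. Since $\iota$ is arbitrary, the proposition follows.
\eproof

\subsection{Constrictions along many lines}

The remaining limits concern convex problems, and they all follow one scheme. For a functional $\E$, let $\mathcal S(\E)$ be the set of pairs $(f,u)$ such that
\[ \E(u)-\int f\cdot u\le\E(v)-\int f\cdot v\qquad\text{for all smooth divergence-free }v. \]
Suppose that $\int|u|\le C\sqrt{\E_n(u)}$, and that $\E(u)\le\liminf\E_n(u_n)$ whenever $u_n\to u$ weakly. We call the latter the \emph{lower bound}. If every smooth $v$ is a weak limit of fields $v_n$ with $\limsup\E_n(v_n)\le\E(v)$, then the minimizers for $\E_n$ subconverge to points of $\mathcal S(\E)$. If one can take $v_n=v$, then all sequences in $\mathcal S(\E_n)$ do so.

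Let $\alpha,\beta$ be smooth and positive. For an integer $J$ and $d>0$, put $n_i=(\cos\frac{\pi i}J,\sin\frac{\pi i}J)$, $1\le i\le J$. Consider the chords $\Gamma$ cut from the open unit square by the lines $x\cdot n_i\in d\,\mathbb Z$, and define
\[ \E_{J,d}(u)=\frac12\int\alpha|u|^2+\sum_\Gamma\int_\Gamma\frac b3|u\cdot n|^3dl,\qquad b=\frac{3\pi d}{4J}\beta . \]
Here $u\cdot n$ is the tangential derivative of the trace of $\psi$.

\begin{lemma}\label{Lscreen}
The set $\mathcal S(\E_{J,d})$ is attainable.
\end{lemma}
\bproof On each chord place points $x_j$ at spacing $t$. Discard those within $\sqrt t$ of another chord or of the boundary of the square. Give $x_j$ the direction normal to its chord, and put $b_j=b(x_j)/t^2$. Two points at distance $t$ on a chord are the tips of a rhombus $\mathcal D_j$ with half-angle $\pi/8$, and of a thinner rhombus $\mathcal D_j'$ with half-angle $\pi/16$. Define
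\[ A_t=\alpha\,G\prod_j(r_j/t)^{a\zeta(r_j/t)\cos2\theta_j} . \]
Here $\zeta$ is a cut-off equal to one near $0$ and supported in $[0,1/4)$. The function $G$ is smooth away from the points and depends only on the angle near each of them. It satisfies $1\le G\le t^{-2}$, equals $t^{-2}$ on the $\mathcal D_j'$, and equals $1$ outside the $\mathcal D_j$. Proposition \ref{P2} applies, and we let $t\to0$.

\emph{Lower bound.} Let $\E_{A_t}(u_t)$ be bounded. Since $\int A_t^{-3}\le C$, the stream functions are bounded in $W^{1,3/2}$, and we may assume that they converge weakly to $\psi$. As $A_t=\alpha$ at distance more than $t$ from the chords, $\int\alpha|\nabla\psi|^2\le\liminf\int A_t|u_t|^2$.

Let $\bar\psi_j$ be the mean of $\psi_t$ on $\mathcal D_j'$. By the weighted Poincar\'e inequality, the limits of $\psi_t$ at the two tips differ from $\bar\psi_j$ by at most $Ct(\int_{\mathcal D_j'}A_t|u_t|^2)^{1/2}$. So, with a consistent orientation,
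\[ \bar\psi_j-\bar\psi_{j-1}=q_j(u_t)+e_j,\qquad\sum e_j^2\le Ct^2,\qquad t^{-2}\sum|e_j|^3\le Ct . \]
Consider the piecewise affine interpolant of the $\bar\psi_j$ along a chord. Its $L^1$ distance from the trace of $\psi_t$ is bounded by a constant times the integral of $|\nabla\psi_t|$ over the $t$-neighborhood of the chord, which tends to zero. Hence, on the segments between crossings, the trace of $\psi$ belongs to $W^{1,3}$, and
\[ \sum_\Gamma\int_\Gamma b|\partial_l\psi|^3\le\liminf\sum_jb_j|q_j(u_t)|^3 . \]
The trace has no jump at a crossing, because it belongs to $H^{1/2}$.

\emph{Upper bound.} Let $v=\curl\psi$ be smooth, and let $m_j$ be the center of $\mathcal D_j$. Choose cut-offs $\chi_j$, rescaled copies of one function, supported within distance $t$ of $m_j$. We require $\chi_j=1$ on $\mathcal D_j$ and $\chi_j=0$ on the other rhombi. Near the tips of $\mathcal D_j$, $\chi_j$ is a function of the angle that varies only within $\pi/8$ of the normal to the chord. Put
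\[ \psi_t=\psi+\sum_j\chi_j\,(\psi(m_j)-\psi). \]
Then $\nabla\psi_t=0$ on the rhombi. Near a tip, $|\nabla\psi_t|\le Ct/r$ in the sectors just mentioned, where $A_t\le C(r/t)^{a/2}$. Elsewhere $|\nabla\psi_t|\le C$. The change in the quadratic energy is therefore $O(t^2)$ per point and $O(t)$ in all. Also $q_j=t\,\partial_l\psi(x_j)+O(t^2)$, except at the ends of the rows of points, where $q_j=O(t)$. Thus $\E_{A_t}(\curl\psi_t)\to\E_{J,d}(v)$.
\eproof

\noindent{\bf Proof of Theorem \ref{T1}:} Assume first that $\alpha,\beta$ are smooth, and let $d\to0$. For smooth $v$, $\E_{J,d}(v)$ tends to
\[ \E_J(v)=\int\frac\alpha2|v|^2+\frac\beta3\,\frac{3\pi}{4J}\sum_{i=1}^J|v\cdot n_i|^3 . \]
For the lower bound, let $\psi_d\rightharpoonup\psi$ in $H^1$ of the square, and let $g$ be a test function. Sum over the chords normal to $n_i$. Then
\[ d\sum_\Gamma\int_\Gamma g\,\partial_l\psi_d=-d\sum_\Gamma\int_\Gamma\psi_d\,\partial_lg\longrightarrow\int g\,\partial_l\psi\,dx . \]
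The inequality $\beta|t|^3/3\ge gt-\frac23\beta^{-1/2}|g|^{3/2}$ and a supremum over $g$ give the lower bound. So $\mathcal S(\E_J)$ is attainable.

Next let $J\to\infty$. Since $\int_0^\pi|\cos\theta|^3d\theta=4/3$, we have $\frac{3\pi}{4J}\sum_i|v\cdot n_i|^3=(1+o(1))|v|^3$ uniformly in $v$. So $\mathcal S(\E_{\alpha,\beta})$ is attainable. Measurable coefficients are reached by one more limit, using smooth coefficients that converge almost everywhere with the same bounds; the lower bound follows from Egorov's theorem. Finally, smooth divergence-free fields are dense among divergence-free fields in $L^3$. Hence $\mathcal S(\E_{\alpha,\beta})$ is the graph of $f\mapsto u_f$.
\eproof

\section{Darcy-Forchheimer as a limit of Navier-Stokes - Domain with a Fracture}

We give the fracture a small width $w$ and line it with two layers of low permeability.

\medskip
\noindent{\bf Proof of Theorem \ref{T2}:} Define
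\[ (\alpha_w,\beta_w)=\begin{cases}(w\alpha_\gamma,\ w^2\beta_\gamma)&\text{for }|x_2|<w/2,\\(\kappa/w,\ 1)&\text{for }w/2<|x_2|<3w/2,\\(\alpha,\ \beta+w)&\text{elsewhere.}\end{cases} \]
By Theorem \ref{T1} the minimizers for $\E_{\alpha_w,\beta_w}$ form an attainable set. Also $\int\alpha_w^{-1}\le C$. We apply the scheme of Section 4.2 as $w\to0$, where smooth now means smooth up to $\gamma$ from each side.

\emph{Lower bound.} Let $u_w$ have bounded energy. The stream functions, suitably normalized, are locally bounded in $BV$, and are bounded in $H^1$ outside the three layers. Let $\psi$ be their limit. The traces of $\psi_w$ at $x_2=\pm3w/2$ converge in $L^2$ to $\psi^\pm$. In the two linings $\int|\nabla\psi_w|^2\le Cw$. So the traces at $x_2=\pm w/2$, and the means of $\psi_w$ across the linings, also converge to $\psi^\pm$. It follows that the integral of $u_{w,1}$ across the middle layer converges to $u_\gamma$. Likewise the means of $u_{w,2}$ across the linings converge in distributions to $u_2^\pm$. Jensen's inequality in $x_2$ and weak lower semicontinuity give $\E_\gamma(\curl\psi)\le\liminf\E_{\alpha_w,\beta_w}(u_w)$.

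\emph{Upper bound.} Let $\psi$ be smooth up to $\gamma$ from each side. Compress it affinely in $x_2$ from $(0,1)$ onto $(3w/2,1-3w/2)$. Extend it by $\psi^\pm(x_1)$ in the linings, and interpolate linearly across the middle layer. The velocity is $(0,u_2^\pm)$ in the linings and $(u_\gamma/w,O(1))$ in the middle layer. Its energy tends to $\E_\gamma(\curl\psi)$.

Such fields are dense in energy. Indeed, mollification in $x_1$ approximates $\psi$ in $H^1$, or in $W^{1,3}$ if $\beta\not\equiv0$, and approximates its traces in $H^1(\gamma)$. One may then smooth in $x_2$. Thus the limit points are the minimizers ${\bf u}_f$.
\eproof

\appendix
\section{Appendix}

\subsection{The Brinkman term}

The following is the planar case of Allaire's theorem \cite{Al}. We include the proof because our coefficient is variable and our domain has no boundary.

\begin{lemma}\label{LBr}
Fix $\rho,\mu>0$ and a smooth positive $M$. Let $K_n$ be the union of the discs with centers $x_i\in n^{-1}\mathbb Z^2$ and radii $r_i=\exp(-4\pi\mu n^2/M(x_i))$. If $f_n\to f$ uniformly, any solutions $u_n$ of $(\mathcal P_{NS})$ have a subsequence converging weakly in $H^1$ to a solution of
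\[ \rho\,u\cdot\nabla u-\mu\Delta u+Mu+\nabla p=f,\qquad\dv u=0\qquad\text{in }\T. \]
\end{lemma}
\bproof Let $v$ be smooth and divergence free, and put $r=1/(4n)$. Let $w_i$ solve the Stokes equations in the annulus $r_i<|x-x_i|<r$, with $w_i=v(x_i)$ on the inner disc and $w_i=0$ outside the outer one. For $x_i=0$ and $v(x_i)=e_1$, its stream function is $x_2$ times a combination of $1,\log|x|,|x|^2,|x|^{-2}$. Solving for the coefficients shows that $\int|\nabla w_i|^2=O(n^{-2})$. It also shows that the traction on the outer circle, for unit viscosity, is $O(1/n)$ pointwise and has integral
\[ -\frac{4\pi+o(1)}{\log(r/r_i)}\,v(x_i)=-\frac{M(x_i)+o(1)}{\mu n^2}\,v(x_i). \]
Let $v_n=v-\sum w_i-\sum\curl(\zeta_i\psi_i)$. Here $\psi_i$ is the stream function of $v-v(x_i)$ vanishing at $x_i$, and $\zeta_i$ is a cut-off between the radii $r_i$ and $2r_i$. The last sum tends to zero in $H^1$. So $v_n$ is divergence free, vanishes on $K_n$, and converges weakly to $v$ in $H^1$.

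Let $u_n\rightharpoonup u$ in $H^1$, with $u_n$ divergence free and zero on $K_n$. Integrate by parts in each annulus, and replace $u_n$ on the outer circle by its mean over the lattice cell. By the trace and Poincar\'e inequalities the total error is $O(1/n)$. We obtain
\[ \mu\int\nabla u_n:\nabla v_n\longrightarrow\mu\int\nabla u:\nabla v+\int Mu\cdot v . \]
If $\nabla u_n\to0$ in $L^2$, then $u$ is constant, and taking $v=u$ shows that $u=0$. So Poincar\'e's inequality holds for such fields uniformly in $n$. The energy identity then bounds the solutions in $H^1$. We conclude by testing with $v_n$, the inertial term converging by compactness in $L^4$.
\eproof

\subsection{The pressure in the fluid at rest}

The next lemma says that the pressure in a region at rest cannot exceed the head of the moving fluid. No regularity of that region is assumed. We use the structure theory of $BV$ functions in \cite[Chapters 2 and 3]{AFP}.

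\begin{lemma}\label{Ldead}
Let $\mathcal O\subset\R^2$ be open and connected. Let $\psi\in H^1_{loc}(\mathcal O)$ be continuous, with $0\le\psi\le q$, and harmonic in $\mathcal C=\{0<\psi<q\}\neq\emptyset$. Let $u=\curl\psi$, and let $\Phi\in L^\infty(\mathcal O)$ satisfy
\[ \nabla\Phi+\dv\big(u\otimes u-\tfrac12|u|^2I\big)=0 . \]
If $\Phi\le0$ almost everywhere in $\mathcal C$, then $\Phi\le0$ almost everywhere in $\mathcal O$.
\end{lemma}
\bproof It suffices to show that $w=(\Phi-\iota)_+$ is locally constant for every $\iota>0$. By symmetry we may work in a small disc where $\psi<q$. There $\psi$ is subharmonic, and $\nu=\Delta\psi$ is a positive measure carried by $Z=\{\psi=0\}$. Testing the harmonicity of $\psi$ with $\zeta\min(\psi,t)$ gives, for cut-offs $\zeta$,
\begin{equation}\label{Cacc}
\lim_{t\to0}\frac1t\int_{\{\psi<t\}}\zeta|u|^2=\int\zeta\,d\nu,\qquad\int\zeta|u|^2=-\int\psi\,\nabla\zeta\cdot\nabla\psi .
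\end{equation}

\emph{Linear growth.} With $g=(u_1-iu_2)^2/2$, the equation reads $\bar\partial g=-\partial\Phi$. The Beurling transform maps $L^\infty$ to $BMO$, so $g$ is locally in $BMO$. Suppose that $|Z\cap B_r(x)|\ge cr^2$. Since $g=0$ almost everywhere on $Z$, the mean of $|u|^2$ on $B_{4r}(x)$ is bounded. Poincar\'e's inequality and subharmonicity then give $\psi\le Cr$ on $B_{2r}(x)$.

\emph{Bounded variation.} Let $\Phi_r$ be a mollification of $\Phi$ at scale $r$. The equation gives $|\nabla\Phi_r(x)|\le Cr^{-3}\int_{B_r(x)}|u|^2$. If $\Phi_r(x)>\iota$, then $|Z\cap B_r(x)|\ge c\iota r^2$, and so $\psi\le Cr$ on $B_r(x)$. For $\zeta\ge0$, (\ref{Cacc}) therefore gives
\[ \limsup_{r\to0}\int\zeta\,|\nabla(\Phi_r-\iota)_+|\le C\limsup_{r\to0}\frac1r\int_{\{\psi<Cr\}}\zeta|u|^2\le C\int\zeta\,d\nu . \]
Thus $w\in BV_{loc}$ and $|Dw|\le C\nu$.

\emph{No diffuse part.} By subharmonicity, $\sup_{B_{r/2}}\psi\le Cr^{-2}|B_r\setminus Z|\sup_{B_r}\psi$. At a point of density one of $Z$, iteration gives $\sup_{B_r}\psi=O(r^3)$, and hence $\nu(B_r)=O(r^3)$. The set of these points is therefore $\nu$-null. It contains every point where $w$ has a positive approximate limit. The diffuse part of $Dw$ also vanishes on the set where the approximate limit is zero \cite[Proposition 3.92]{AFP}. So $Dw$ is concentrated on the jump set.

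\emph{No jumps.} The jump set is countably rectifiable. At almost every one of its points $x$, with respect to length, the measures $r^{-1}\nu(x+r\,\cdot)$ converge to $\theta$ times length on the tangent line, for some $\theta\ge0$. Choose coordinates $y$ in which $w$ has the approximate limit $w_1$ on $\{y_2<0\}$ and $w_2<w_1$ on $\{y_2>0\}$. Then $Z$ has density one in the lower half-plane.

By the linear growth, the functions $\psi(x+ry)/r$ are bounded in $H^1_{loc}$. A limit vanishes for $y_2<0$ and has the same Laplacian as $\theta(y_2)_+$, so it equals $\theta(y_2)_+$. The second identity in (\ref{Cacc}) shows that the gradients converge strongly. A weak limit $\Phi_0$ of $\Phi(x+r\,\cdot)$ thus satisfies
\[ \nabla\big(\Phi_0-\tfrac12\theta^21_{\{y_2>0\}}\big)=0 . \]
Since $\Phi_0=w_1+\iota$ for $y_2<0$, we get $\Phi_0\ge w_1+\iota$ for $y_2>0$. But there $\Phi_0\le w_2+\iota$, a contradiction. Hence $Dw=0$.
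\eproof

\begin{thebibliography}{99}
\small
\bibitem{Al} G. Allaire. Homogenization of the Navier-Stokes equations in open sets perforated with tiny holes, I and II. \emph{Arch. Rational Mech. Anal.}, 113:209--298, 1990.
\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.
\bibitem{Am} C. J. Amick. Existence of solutions to the nonhomogeneous steady Navier-Stokes equations. \emph{Indiana Univ. Math. J.}, 33:817--830, 1984.
\bibitem{BMW} M. Balhoff, A. Mikeli\'c, and M. F. Wheeler. Polynomial filtration laws for low Reynolds number flows through porous media. \emph{Transp. Porous Media}, 81:35--60, 2010.
\bibitem{BCT} V. Barcilon, P. Constantin, and E. S. Titi. Existence of solutions to the Stommel-Charney model of the Gulf Stream. \emph{SIAM J. Math. Anal.}, 19:1355--1364, 1988.
\bibitem{BZ} G. Birkhoff and E. H. Zarantonello. \emph{Jets, Wakes, and Cavities}. Academic Press, 1957.
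\bibitem{BMM} A. Bourgeat, E. Maru\v si\'c-Paloka, and A. Mikeli\'c. Weak nonlinear corrections for Darcy's law. \emph{Math. Models Methods Appl. Sci.}, 6, 1996.
\bibitem{CS} M. Camar-Eddine and P. Seppecher. Closure of the set of diffusion functionals with respect to the Mosco-convergence. \emph{Math. Models Methods Appl. Sci.}, 12:1153--1176, 2002.
\bibitem{CLQ} Z. Chen, S. L. Lyons, and G. Qin. Derivation of the Forchheimer law via homogenization. \emph{Transp. Porous Media}, 44:325--335, 2001.
\bibitem{DP} L. De Pascale. The Morse-Sard theorem in Sobolev spaces. \emph{Indiana Univ. Math. J.}, 50:1371--1386, 2001.
\bibitem{FGL} M. Firdaouss, J.-L. Guermond, and P. Le Qu\'er\'e. Nonlinear corrections to Darcy's law at low Reynolds numbers. \emph{J. Fluid Mech.}, 343:331--350, 1997.
\bibitem{Fo} P. Forchheimer. Wasserbewegung durch Boden. \emph{Z. Ver. Deutsch. Ing.}, 45:1782--1788, 1901.
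\bibitem{FRS} N. Frih, J. E. Roberts, and A. Saada. Modeling fractures as interfaces: a model for Forchheimer fractures. \emph{Comput. Geosci.}, 12:91--104, 2008.
\bibitem{Ho} R. M. H\"ofer. Homogenization of the Navier-Stokes equations in perforated domains in the inviscid limit. \emph{Nonlinearity}, 36, 2023. arXiv:2209.06075.
\bibitem{HH} R. M. H\"ofer and E. H\"ubner-Rosenau. Homogenization of the Navier-Stokes equations in a randomly perforated domain in the inviscid limit. arXiv:2604.14792, 2026.
\bibitem{HR} M. H\"orl and C. Rohde. Rigorous derivation of discrete fracture models for Darcy flow in the limit of vanishing aperture. arXiv:2308.03474, 2023.
\bibitem{Ka} T. Kato. Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary. In \emph{Seminar on Nonlinear Partial Differential Equations}, pages 85--98. Springer, 1984.
\bibitem{KR} P. Knabner and J. E. Roberts. Mathematical analysis of a discrete fracture model coupling Darcy flow in the matrix with Darcy-Forchheimer flow in the fracture. arXiv:1401.0193, 2014.
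\bibitem{KW} D. Kriventsov and G. S. Weiss. Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries. arXiv:2306.10131, 2023.
\bibitem{MM} E. Maru\v si\'c-Paloka and A. Mikeli\'c. The derivation of a nonlinear filtration law including the inertia effects via homogenization. \emph{Nonlinear Anal.}, 42:97--137, 2000.
\bibitem{POPB} M. Panfilov, C. Oltean, I. Panfilova, and M. Bu\`es. Singular nature of nonlinear macroscale effects in high-rate flow through porous media. \emph{C. R. M\'ecanique}, 331:41--48, 2003.
\bibitem{Ta} L. Tartar. Incompressible fluid flow in a porous medium: convergence of the homogenization process. Appendix to E. S\'anchez-Palencia, \emph{Non-Homogeneous Media and Vibration Theory}. Springer, 1980.
\bibitem{Wh} S. Whitaker. The Forchheimer equation: a theoretical development. \emph{Transp. Porous Media}, 25:27--61, 1996.
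\bibitem{Zh} V. V. Zhikov. On Lavrentiev's phenomenon. \emph{Russian J. Math. Phys.}, 3:249--269, 1995.
\end{thebibliography}

\end{document}
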